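\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}{\noindent\textbf{Proof.\ }}{\quad$\blacksquare$\medskip}

\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\rm U}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\CAR}{M_{2^\infty}}
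\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\avg}{avg}

\title{\textbf{Orbit spaces of pure states and Dixmier's problem on the Mackey Borel structure}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spaces of unitary orbits of pure states of separable $C^*$-algebras are compared by means of Borel reductions. Three simple $C^*$-algebras are constructed whose orbit spaces are nonstandard and of strictly increasing complexity. This gives a negative answer to Dixmier's 1967 problem on the Mackey Borel structure. The three levels are separated by rigidity theorems valid for all nuclear and for all exact $C^*$-algebras. It is also shown that every countable group with a nonabelian free subgroup has a unitary dual of maximal complexity, while no amenable group does. Up to Borel bireducibility, the countably infinite linear groups therefore have exactly three unitary duals.
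\end{abstract}

\section{Introduction}

Geometric representation theory has two tasks: to build irreducible representations from orbits, and to describe the space of orbits that parametrizes them. For the unitary group $\U_A$ of a $C^*$-algebra $A$, the first task was taken up by Belti\c t\u a and Ratiu \cite{BR07}. They realized the restricted GNS representations in reproducing kernel spaces of sections of homogeneous vector bundles (see also \cite{BN12}). By the theorem of Glimm and Kadison \cite{GK60}, the irreducible representations so obtained are parametrized by the space $\widehat A=P(A)/\U_A$ of unitary orbits of pure states. This space, the spectrum of $A$, is the subject of the present paper.

For separable $A$, Glimm \cite{Gl61} proved that the Mackey Borel structure of $\widehat A$ is standard exactly when $A$ is of type~I. In 1967 Dixmier asked whether this structure is the same for all simple separable $C^*$-algebras for which it is not standard (see \cite{Fa12}). A positive answer would mean that, beyond type~I, the orbit space retains nothing of the algebra. As in \cite{Fa12} and \cite{Ts15}, maps between spectra are understood to be induced by Borel maps between the spaces of pure states.

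We show that the answer is negative. There are simple separable $C^*$-algebras with nonstandard spectra of three strictly increasing degrees of complexity (Theorem~\ref{main}). The second degree is not attained by any nuclear algebra (Theorem~\ref{nuclear}), and the third is not attained by any exact algebra (Theorem~\ref{exact}). We also prove that the unitary dual of a countable group containing the free group $\F_2$ contains a copy of the spectrum of every separable $C^*$-algebra (Theorem~\ref{universal}). Together these results classify the unitary duals of all countably infinite groups that are amenable or contain $\F_2$, in particular of all such linear groups (Theorem~\ref{groups}).

The earlier results pointed towards a positive answer. Elliott \cite{El77} obtained one for simple AF algebras. Farah \cite{Fa12} and Kerr, Li and Pichot \cite{KLP10} showed that no nonstandard spectrum is classifiable by countable structures. The work closest to ours is that of Thomas \cite{Ts15}. Building on results of Elliott and Sutherland, he explained that all countable amenable groups not of type~I have Borel isomorphic duals. He also showed that the dual of $\F_2$ has maximal complexity, and raised the question whether nonamenable groups have more complicated duals than amenable ones. To our knowledge, no two nonstandard spectra had been distinguished.

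Several of our tools come from elsewhere. Strong ergodicity is a classical obstruction to maps into hyperfinite equivalence relations \cite{JS87}, \cite{HK05}, and expanders are a classical obstruction to exactness \cite{Gr03}, \cite{BO08}. We make both apply to pure states by means of Haagerup's approximate diagonals \cite{Ha83}. Related averaging maps were used for a different purpose in \cite{KOS03}.

The paper is arranged as follows. Section~2 sets up the comparison of orbit spaces and produces a simple algebra of maximal complexity. Sections 3 and~4 contain the rigidity theorems for nuclear and for exact algebras. In Section~5 we construct irreducible representations of a group containing $\F_2$ in spaces of sections of homogeneous bundles. Section~6 combines these results into Theorems \ref{main} and~\ref{groups} and says what remains open.

\section{Unitary orbits and Borel reductions}

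Throughout the paper, $C^*$-algebras are separable and unital. Adjoining a unit adds just one point to the spectrum.

\begin{notation}
\normalfont
For a $C^*$-algebra $A$ we denote by $\U_A$ its unitary group and by $P(A)$ the Polish space of its pure states with the weak$^*$ topology. We put $u\cdot\varphi=\varphi(u^*\,\cdot\,u)$ for $u\in\U_A$. For $\varphi,\psi\in P(A)$ we write $\varphi\approx\psi$ if their GNS representations are unitarily equivalent. By \cite{GK60}, this happens if and only if $\psi\in\U_A\cdot\varphi$, and otherwise $\|\varphi-\psi\|=2$. So $\varphi\approx\psi$ if and only if $\|u\cdot\varphi-\psi\|\le1$ for some $u$ in a fixed countable dense subset of $\U_A$. In particular $\approx$ is a Borel relation.

Put
$$\kappa(\varphi,\psi)=1-\tfrac14\|\varphi-\psi\|^2 .$$
If $\varphi$ and $\psi$ are the vector states given by rank-one projections $p$ and $q$ in an irreducible representation, then
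\begin{equation}\label{transition}
\|\varphi-\psi\|=\|p-q\|_1\quad\mbox{and}\quad\kappa(\varphi,\psi)=\Tr(pq).
\end{equation}
Thus on each orbit $\kappa$ is the squared modulus of the scalar reproducing kernel of \cite{BR07}.

Finally, $\CAR$ denotes the CAR algebra. For a countable group $\Gamma$ we denote by $\widehat\Gamma$ the spectrum of the full group $C^*$-algebra $C^*(\Gamma)$, that is, the unitary dual of $\Gamma$.
\end{notation}

\begin{definition}
\normalfont
We write $\widehat A\le\widehat B$ if there is a {\bfi Borel reduction}, that is, a Borel map $f\colon P(A)\to P(B)$ such that
$$\varphi\approx\psi\iff f(\varphi)\approx f(\psi).$$
If also $\widehat B\le\widehat A$, the two spectra are {\bfi bireducible}; if not, we write $\widehat A<\widehat B$. We call $\widehat B$ {\bfi universal} if $\widehat A\le\widehat B$ for all $A$.
\end{definition}

Isomorphic spectra are bireducible. We shall distinguish spectra by the families of states that they carry. An {\bfi action} will mean a measure preserving action of a countable group $\Gamma$ on a standard probability space $(X,\mu)$.

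\begin{definition}
\normalfont
An {\bfi invariant family} in $P(A)$ over an action is a $\mu$-measurable map $X\to P(A)$, $x\mapsto\varphi_x$, such that $\varphi_{\gamma x}\approx\varphi_x$ for all $\gamma\in\Gamma$ and almost all $x$. It is {\bfi trivial} if almost all the $\varphi_x$ lie in a single unitary orbit.
\end{definition}

\begin{remark}\label{families}
\normalfont
\begin{itemize}
\item[(i)] For a nontrivial invariant family over an ergodic action, the preimage of every unitary orbit is null. By Fubini's theorem, $\varphi_x\not\approx\varphi_y$ for almost all $(x,y)\in X\times X$.
\item[(ii)] A Borel reduction takes nontrivial invariant families to nontrivial invariant families. So does any injective map $\widehat A\to\widehat B$ whose graph pulls back to an analytic subset of $P(A)\times P(B)$, since it has a universally measurable lifting by the Jankov--von Neumann theorem. Our nonreducibility results therefore exclude such maps as well.
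\end{itemize}
\end{remark}

\begin{example}\label{crossed}
\normalfont
Let $\Gamma$ act by homeomorphisms on a compact metrizable space $X$, and let $E\colon A=C(X)\rtimes_r\Gamma\to C(X)$ be the canonical conditional expectation. Put $\varphi_x(a)=E(a)(x)$. If $x$ has trivial stabilizer, the GNS representation of $\varphi_x$ is the natural one on $\ell^2(\Gamma x)$. It is irreducible, and $\Gamma x$ is the point spectrum of its restriction to $C(X)$. So if $\mu$ is a nonatomic invariant probability measure for which the action is essentially free, then $x\mapsto\varphi_x$ is a nontrivial invariant family.
\end{example}

The next statement uses inductive limits of the kind considered in \cite{Da00}.

\begin{proposition}\label{simple}
The dual $\widehat{\F}_\infty$ is universal, and there is a simple $C^*$-algebra with universal spectrum.
\end{proposition}

\begin{proof}
Every $C^*$-algebra is a quotient of $B=C^*(\F_\infty)$, and composition with a quotient map is a reduction. This proves the first assertion.

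The algebra $B$ is residually finite-dimensional \cite{Ch80}. Put $B_0=B$ and $B_{n+1}=M_{1+k_n}(B_n)$, with the embeddings
$$b\mapsto{\rm diag}(b,\rho_n(b)\otimes1).$$
Here $\rho_n\colon B_n\to M_{k_n}(\C)$ is a unital representation, chosen so that $\|\rho_n(b)\|\ge\|b\|/2$ for the first $n$ terms $b$ of fixed dense sequences in $B_0,\dots,B_n$. If $0\ne b\in B_m$, then $\rho_n(b)\ne0$ for large $n$, and then $b$ generates $B_{n+1}$ as an ideal. Hence $A=\varinjlim B_n$ is simple.

Each $B_n$ is a matrix algebra over $B$. The maps taking the upper left entry are compatible and define a unital completely positive map $\theta\colon A\to B$. For $\varphi\in P(B)$ the state $\varphi\circ\theta$ is pure on every $B_n$, hence pure. Since $(u\cdot\varphi)\circ\theta=u\cdot(\varphi\circ\theta)$ for $u\in\U_{B_0}$, the continuous map $\varphi\mapsto\varphi\circ\theta$ preserves equivalence.

Conversely, let $\varphi\circ\theta\approx\psi\circ\theta$. Then $\|u\cdot(\varphi\circ\theta)-\psi\circ\theta\|<2$ for some $n$ and some $u\in\U_{B_n}$, so the restrictions of the two states to $B_n$ are equivalent. Their GNS representations are the matrix amplifications of those of $\varphi$ and $\psi$. Thus $\varphi\approx\psi$.
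\end{proof}

\section{Averaging maps and nuclear $C^*$-algebras}

By a criterion of Powers \cite{Po67}, two pure states of $\CAR$ are equivalent exactly when they become close in norm on the tails of the infinite tensor product. We first set up a substitute for these tails in an arbitrary nuclear algebra.

\begin{construction}\label{averaging}
\normalfont
Let $C$ be a nuclear $C^*$-algebra. Haagerup \cite{Ha83} proved that $C$ has a virtual diagonal in the weak$^*$ closed convex hull of $\{a^*\otimes a\mid\|a\|\le1\}$. By the Hahn--Banach theorem this can be restated as follows. For every finite set $\Phi\subseteq C$ and every $\varepsilon>0$ there are $a_1,\dots,a_m\in C$ such that
$$\sum_i\|a_i\|^2\le1,\qquad\Bigl\|1-\sum_ia_i^*a_i\Bigr\|\le\varepsilon,\qquad
\Bigl\|\sum_i(ca_i^*\otimes a_i-a_i^*\otimes a_ic)\Bigr\|\le\varepsilon\quad(c\in\Phi),$$
where the last norm is the projective tensor norm.

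The corresponding {\bfi averaging map} is $T(y)=\sum_ia_i^*ya_i$. It is defined for $y\in C$, and also for $y\in\Bc(\Kc)$ whenever $C$ is represented unitally on a Hilbert space $\Kc$. In both cases $T$ is a completely positive contraction, and
\begin{equation}\label{central}
\|cT(y)-T(y)c\|\le\varepsilon\|y\|\quad\mbox{for }c\in\Phi.
\end{equation}
\end{construction}

\begin{lemma}\label{tails}
Every nuclear $C^*$-algebra $A$ has a sequence of averaging maps $T_n$ such that $\|T_n(1)-1\|\to0$ and, for all $\varphi,\psi\in P(A)$,
$$\lim_{n\to\infty}\|(\varphi-\psi)\circ T_n\|=
\begin{cases}0&\mbox{if }\varphi\approx\psi,\\ 2&\mbox{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
Apply Construction~\ref{averaging} with $\varepsilon=2^{-n}$ to the first $n$ terms of a dense sequence in $A$. If $\psi=u\cdot\varphi$, then
$$\|(\varphi-\psi)\circ T_n\|\le\sup_{\|y\|\le1}\|uT_n(y)-T_n(y)u\|\to0.$$
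The functional $\varphi\circ T_n$ is a finite sum of positive vector functionals in the GNS representation of $\varphi$, and likewise for $\psi$. So if $\varphi\not\approx\psi$, the two functionals are disjoint. The norm of their difference is then $\varphi(T_n(1))+\psi(T_n(1))$, which tends to~$2$.
\end{proof}

We shall use the inequalities
\begin{equation}\label{PS}
\|v-w\|_2^2\le\|v^2-w^2\|_1\le\|v-w\|_2\,\|v+w\|_2
\end{equation}
for positive Hilbert--Schmidt operators. The first is due to Powers and St\o rmer \cite{PS70}, and the second follows from $2(v^2-w^2)=(v-w)(v+w)+(v+w)(v-w)$.

An action is {\bfi strongly ergodic} if $\mu(Y_n)(1-\mu(Y_n))\to0$ for every sequence of measurable sets such that $\mu(Y_n\triangle\gamma Y_n)\to0$ for all $\gamma\in\Gamma$. This holds if the action has spectral gap, that is, if $L^2(X)\ominus\C1$ has no almost invariant vectors.

\begin{theorem}\label{nuclear}
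If $A$ is nuclear, then every invariant family in $P(A)$ over a strongly ergodic action is trivial.
\end{theorem}

\begin{proof}
Suppose that $x\mapsto\varphi_x$ is a nontrivial invariant family, and let $T_n$ be as in Lemma~\ref{tails}. By Remark~\ref{families}(i),
$$\iint\|(\varphi_x-\varphi_y)\circ T_n\|\,d\mu(x)\,d\mu(y)\to2.$$
By nuclearity there are unital completely positive maps $\alpha_j\colon A\to M_{k_j}(\C)$ and $\beta_j\colon M_{k_j}(\C)\to A$ with $\beta_j\circ\alpha_j\to{\rm id}_A$ pointwise. For $f\in A^*$ we have $\|f\circ\beta_j\circ\alpha_j\|\le\|f\circ\beta_j\|\le\|f\|$, hence $\|f\circ\beta_j\|\to\|f\|$. By dominated convergence we can choose $j(n)$ so that the maps $\Theta_n=T_n\circ\beta_{j(n)}$ satisfy
\begin{equation}\label{far}
\iint\|(\varphi_x-\varphi_y)\circ\Theta_n\|\,d\mu(x)\,d\mu(y)\to2.
\end{equation}

Let $v_n(x)$ be the positive square root of the density matrix of $\varphi_x\circ\Theta_n$. It depends measurably on $x$ and lies in the Euclidean space $W_n$ of Hermitian matrices of size $k_{j(n)}$. The number $\|v_n(x)\|_2^2=\varphi_x(T_n(1))$ lies in $[1-2^{-n},1]$. Let $\vartheta_n(x,y)$ be the angle between $v_n(x)$ and $v_n(y)$.

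The first inequality in \eqref{PS} and Lemma~\ref{tails} show that $\vartheta_n(x,\gamma x)\to0$ for every $\gamma$ and almost every $x$. The second inequality in \eqref{PS} gives
$$\|(\varphi_x-\varphi_y)\circ\Theta_n\|^2\le4-4\,(v_n(x)\mid v_n(y))^2.$$
So by \eqref{far}, $\vartheta_n\to\pi/2$ in measure on $X\times X$.

We now cut by a random hyperplane, as in \cite{GW95}. Let $g$ be a uniformly distributed unit vector of $W_n$, and put $Y=\{x\in X\mid(v_n(x)\mid g)>0\}$. The probability that $Y$ contains exactly one of two given points $x,y$ is $\vartheta_n(x,y)/\pi$. Hence, as $n\to\infty$,
\begin{align*}
{\mathbb E}\,\mu(Y\triangle\gamma^{-1}Y)&=\frac1\pi\int\vartheta_n(x,\gamma x)\,d\mu(x)\to0,\\
{\mathbb E}\,2\mu(Y)(1-\mu(Y))&=\frac1\pi\iint\vartheta_n(x,y)\,d\mu(x)\,d\mu(y)\to\frac12.
\end{align*}
Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. Since $(t-\frac12)^2=\frac14-t(1-t)$, the expectation of
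$$\bigl(\mu(Y)-\tfrac12\bigr)^2+\sum_j2^{-j}\mu(Y\triangle\gamma_jY)$$
tends to $0$. Choosing a suitable $g$ for each $n$, we obtain sets $Y_n$ with $\mu(Y_n)\to\frac12$ and $\mu(Y_n\triangle\gamma Y_n)\to0$ for all $\gamma$. This contradicts strong ergodicity.
\end{proof}

Strong ergodicity cannot be replaced by nonamenability. The next example embeds the whole orbit space of a free action of $\F_2$ into the spectrum of $\CAR$. It rests on the homology covers used in \cite{AGS12}, and it is not needed later.

\begin{example}\label{sharp}
\normalfont
Put $N_0=\F_2$, and let $N_{k+1}$ be generated by the squares of the elements of $N_k$. Let $G_k$ be the quotient of the Cayley tree of $\F_2$ by $N_k$. It is a finite graph with vertex set $\F_2/N_k$; let $E_k$ be its edge set and $g_k$ its girth. An element of $N_k$ lies in $N_{k+1}$ exactly when the corresponding loop in $G_k$ crosses each edge an even number of times. Hence $g_{k+1}\ge2g_k$. So $\F_2$ acts freely by right translations on the compact group $X=\varprojlim\F_2/N_k$, preserving the Haar measure.

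For $x\in X$, take a path in $G_{k+1}$ from the identity to the image of $x$. Let $c_k(x)\in\{0,1\}^{E_k}$ record how often, modulo~$2$, its projection to $G_k$ crosses each edge. This vector does not depend on the path, and it determines the image of $x$ in $G_{k+1}$. For $x,y\in X$, let $d_k$ be the distance between their images in $G_k$, and let $h_k$ be the number of edges on which $c_k(x)$ and $c_k(y)$ differ. Then
$$\min(d_{k+1},g_k)\le h_k\le d_{k+1}.$$
The upper bound is clear. If $h_k<g_k$, these edges form a forest whose boundary modulo~$2$ is the sum of the images of $x$ and $y$. So they form a path, and its lift joins the images of $x$ and $y$ in $G_{k+1}$. This gives the lower bound.

If $x$ and $y$ lie in the same orbit, then $(d_k)$ is bounded and $\sum h_k/g_k<\infty$. Otherwise $(d_k)$ is unbounded, so $d_{k+1}>d_k$ for infinitely many $k$. For these $k$ we have two distinct reduced paths in $G_k$ with the same endpoints and with lengths $d_k$ and $d_{k+1}$. Hence $d_{k+1}\ge g_k/2$, so $h_k\ge g_k/2$ and $\sum h_k/g_k=\infty$.

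Choose unit vectors $\zeta_k^0,\zeta_k^1\in\C^2$ with scalar product $1-1/g_k$. Let $\varphi_x$ be the product state of $\bigotimes_k\bigotimes_{e\in E_k}M_2(\C)$ given by the vectors $\zeta_k^{c_k(x)(e)}$. By von Neumann's criterion for product states, $\varphi_x\approx\varphi_y$ if and only if $\sum h_k/g_k<\infty$, that is, if and only if $x$ and $y$ lie in the same orbit.
\end{example}

\section{Expanders and exact $C^*$-algebras}

An exact algebra embeds into a nuclear one, but an invariant family need not extend to an invariant family on the larger algebra. In this section we therefore extend one representation at a time and work inside a single unitary orbit.

\begin{definition}
\normalfont
A countable group $\Gamma$ {\bfi contains an expander} if there are a finite set $S\subseteq\Gamma$, a constant $c$, and finite regular graphs with vertex sets $V_n\subseteq\Gamma$, $|V_n|\to\infty$, with the following properties. If $v$ and $w$ are adjacent, written $v\sim w$, then $vw^{-1}\in S$. Moreover,
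\begin{equation}\label{poincare}
\avg_{v,w\in V_n}\|f(v)-f(w)\|^2\le c\avg_{v\sim w}\|f(v)-f(w)\|^2
\end{equation}
for every map $f$ from $V_n$ into a Hilbert space, where $\avg$ denotes the arithmetic mean.
\end{definition}

Such groups exist. Refining Gromov's construction \cite{Gr03}, Osajda \cite{Os20} found a finitely generated group whose Cayley graph contains isometric copies of an expander sequence.

\begin{theorem}\label{exact}
Let $\Gamma$ contain an expander and let $A$ be exact. Then every invariant family in $P(A)$ over a mixing action of $\Gamma$ is trivial.
\end{theorem}

\begin{proof}
Suppose that $x\mapsto\varphi_x$ is a nontrivial invariant family. We first show that
\begin{equation}\label{decay}
\int\kappa(\varphi_x,\varphi_{\gamma x})\,d\mu(x)\to0\quad\mbox{as }\gamma\to\infty.
\end{equation}
Take a dense sequence $(b_i)$ in the unit ball of $A$. The functions
$$\kappa_j(\varphi,\psi)=1-\tfrac14\max_{i\le j}|\varphi(b_i)-\psi(b_i)|^2$$
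are continuous on the square of the compact state space, and they decrease to $\kappa$. By mixing, the distribution of $(\varphi_x,\varphi_{\gamma x})$ converges weakly to that of $(\varphi_x,\varphi_y)$ with $x,y$ independent. So the upper limit in \eqref{decay} is at most $\iint\kappa_j(\varphi_x,\varphi_y)\,d\mu(x)\,d\mu(y)$ for every $j$. These numbers tend to $0$ by Remark~\ref{families}(i), which proves \eqref{decay}. Since $|V_n|\to\infty$, it follows that
\begin{equation}\label{small}
\int K_n\,d\mu\to0,\quad\mbox{where }K_n(x)=\avg_{v,w\in V_n}\kappa(\varphi_{vx},\varphi_{wx}).
\end{equation}

Fix $\varepsilon>0$ with $(1+2c)\varepsilon\le1/2$. As $\U_A$ is separable, there are a finite set $\Phi\subseteq\U_A$ and a set $X_0$ with $\mu(X_0)>1-\varepsilon$ such that
$$\min_{u\in\Phi}\|\varphi_{sx}-u\cdot\varphi_x\|<\varepsilon\quad\mbox{for all }x\in X_0\mbox{ and }s\in S.$$
Let $\delta_n(x)$ be the proportion of those $w\in V_n$ for which $wx\notin X_0$. Then $\int\delta_n\,d\mu\le\varepsilon$. By \cite{KP00}, $A$ embeds unitally into the nuclear algebra $C={\mathcal O}_2$. Choose $a_1,\dots,a_m\in C$ for $\Phi$ and $\varepsilon$ as in Construction~\ref{averaging}. Note that $m$ depends neither on $n$ nor on~$x$.

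Fix $x$ such that all the $\varphi_{\gamma x}$ are equivalent; almost every $x$ has this property. Extend $\varphi_x$ to a state of $C$, with GNS space $\Kc$. The GNS space of $\varphi_x$ is an irreducible $A$-invariant subspace of $\Kc$, and each $\varphi_{vx}$ is given by the projection $p_v$ onto a line in this subspace. Put
$$T_*(p)=\sum_{i=1}^ma_ipa_i^*\quad\mbox{and}\quad r_v=T_*(p_v).$$
Since $\sum\|a_i\|^2\le1$, the map $T_*$ is contractive for both the trace norm and the Hilbert--Schmidt norm. The positive operator $r_v$ has rank at most $m$ and trace in $[1-\varepsilon,1]$.

Let $v\sim w$ and $wx\in X_0$. By \eqref{transition} there is $u\in\Phi$ with $\|p_v-up_wu^*\|_1<\varepsilon$. By \eqref{central} and duality, $\|T_*(up_wu^*-p_w)\|_1\le\varepsilon$. Hence $\|r_v-r_w\|_1\le2\varepsilon$. On the remaining edges this norm is at most $2$. The graph being regular, \eqref{PS} and \eqref{poincare} give
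$$\avg_{v,w}\|r_v^{1/2}-r_w^{1/2}\|_2^2\le2c\,(\varepsilon+\delta_n(x)),$$
and therefore
\begin{equation}\label{lower}
\avg_{v,w}\Tr(r_v^{1/2}r_w^{1/2})\ge1-\varepsilon-c\,(\varepsilon+\delta_n(x)).
\end{equation}

On the other hand, $r_v^{1/2}r_w^{1/2}$ has rank at most $m$, so the square of its trace is at most $m\Tr(r_vr_w)$. With $\bar p=\avg_vp_v$ we obtain from \eqref{transition}
$$\Bigl(\avg_{v,w}\Tr(r_v^{1/2}r_w^{1/2})\Bigr)^2\le m\|T_*(\bar p)\|_2^2\le m\|\bar p\|_2^2=mK_n(x).$$
Together with \eqref{lower}, this yields
$$1-\varepsilon-c\,(\varepsilon+\delta_n(x))\le(mK_n(x))^{1/2}$$
for almost all $x$. Both sides are measurable and do not involve the chosen extension of $\varphi_x$. Integrating, we get $\frac12\le(m\int K_n\,d\mu)^{1/2}$ for all $n$, contrary to \eqref{small}.
\end{proof}

\begin{corollary}\label{notuniversal}
The spectrum of an exact $C^*$-algebra is never universal.
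\end{corollary}

\begin{proof}
Let $\Gamma$ contain an expander. Its Bernoulli action on $X=\{0,1\}^\Gamma$ is mixing and essentially free. By Example~\ref{crossed}, Remark~\ref{families}(ii) and Theorem~\ref{exact}, the spectrum of $C(X)\rtimes_r\Gamma$ is not reducible to that of an exact algebra.
\end{proof}

\section{Free subgroups and homogeneous bundles}

Let $\Gamma$ be a countable group with a nonabelian free subgroup. Induction from that subgroup need preserve neither irreducibility nor inequivalence. We repair this by marking each representation with a fixed three-dimensional tensor factor, and by enlarging the subgroup as far as the marking allows. The intertwiners are then computed by Mackey's double coset method \cite{Ma51}.

The proper closed subgroups of $\SO(3)$ are virtually abelian. Hence every nonabelian free subgroup of $\SO(3)$ is dense and acts irreducibly on $\C^3$.

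\begin{lemma}\label{rigid}
The free group $F$ on a countably infinite set $S$ embeds into $\SO(3)$ in such a way that the following holds. If $k\in\SO(3)$ and for infinitely many $s\in S$ there is $n\ge1$ with $ks^nk^{-1}\in F$, then $k\in F$.
\end{lemma}

\begin{proof}
Choose real skew-symmetric $3\times3$ matrices $y_s$, $s\in S$, whose entries above the diagonal are jointly algebraically independent over ${\mathbb Q}$. Identify $s$ with the Cayley transform $(1-y_s)(1+y_s)^{-1}$. Let $\K_s$ be the field generated by the entries of all the $y_t$ with $t\ne s$.

We claim that $\SO(3,\K_s)$ and $s$ generate the free product $\SO(3,\K_s)*\Z$. Otherwise there is a relation
$$g_0s^{n_1}g_1\cdots s^{n_l}g_l=1$$
with $l\ge1$, $n_i\ne0$, $g_i\in\SO(3,\K_s)$, and $g_i\ne1$ for $0<i<l$. By algebraic independence, it remains true when $s$ is replaced by any Cayley transform. By Zariski density it then holds for all $s$ in $\SO(3,\C)\simeq{\rm PGL}(2,\C)$. Choose a loxodromic M\"obius transformation $t$ whose pair of fixed points is disjoint from its image under each $g_i$, $0<i<l$. For $s=t^N$ and $N\to\infty$, the left-hand side converges to a constant map on the sphere minus one point. This contradiction proves the claim. In particular, $S$ generates a free group freely.

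Let $k$ be as in the statement. Take powers $a,b\ne1$ of two distinct elements of $S$ such that $a'=kak^{-1}$ and $b'=kbk^{-1}$ lie in $F$. Then take $s\in S$ which occurs in none of $a,b,a',b'$ and satisfies $ks^nk^{-1}\in F$ for some $n\ge1$. By Schur's lemma, the linear system $za=a'z$, $zb=b'z$ has the one-dimensional solution space $\C k$. Its coefficients lie in $\K_s$, so $k=\lambda k_0$ with $k_0\in M_3(\K_s)$. From $k^{\top}k=1$ and $\det k=1$ we get $\lambda^2,\lambda^3\in\K_s$. Thus $k\in\SO(3,\K_s)$.

Now $ks^nk^{-1}$ lies in the subgroup $F=\langle S\setminus\{s\}\rangle*\langle s\rangle$ of $\SO(3,\K_s)*\langle s\rangle$. Uniqueness of normal forms gives $k\in\langle S\setminus\{s\}\rangle$.
\end{proof}

\begin{construction}\label{marking}
\normalfont
Let $F\subseteq\SO(3)$ be as in Lemma~\ref{rigid}, and split $S$ into three infinite sets $S_0,S_1,S_2$. Let $R$ be the normal closure of $S_0$ in $F$. Let $r\colon F\to\langle S_2\rangle\simeq\F_\infty$ be the retraction that kills $S_0\cup S_1$.

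Choose a homomorphism $q\colon F\to\SL(2,\C)$ that kills $S_0$, such that $q(S_1)$ is dense and $\Tr q(f)\notin[-2,2]$ for all $f\notin R$. This is possible: take the $q(s)$, $s\in S_1\cup S_2$, independently at random, with a common law equivalent to the Haar measure. The trace of a nontrivial word is a nonconstant holomorphic function of its letters, so both requirements hold almost surely.

Fix a nontrivial irreducible unitary representation $\omega$ of $\SL(2,\C)$. By the Howe--Moore theorem \cite{HM79}, its coefficients vanish at infinity. For a unitary representation $\pi$ of $\langle S_2\rangle$, define a representation of $F$ on $\Kc_\pi=\C^3\otimes\Hc_\omega\otimes\Hc_\pi$ by
$$\rho_\pi(f)=f\otimes\omega(q(f))\otimes\pi(r(f)).$$
It has the following properties:
\begin{itemize}
\item[(a)] $\rho_\pi(f)=f\otimes1\otimes1$ for $f\in R$.
\item[(b)] For $f\notin R$, the operator $\rho_\pi(f)$ has no nonzero finite-dimensional invariant subspace, because its powers tend weakly to $0$.
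\item[(c)] The intertwiners from $\rho_\pi$ to $\rho_{\pi'}$ are the operators $1\otimes1\otimes Z$, where $Z$ intertwines $\pi$ and $\pi'$. Indeed, commutation with $S_0$ makes an intertwiner trivial on the first factor, and commutation with $S_1$ then makes it trivial on the second.
\end{itemize}
\end{construction}

\begin{construction}\label{bundle}
\normalfont
Let $\Gamma$ be a countable group containing $\F_2$, and identify $F$ with a subgroup of $\Gamma$. Consider the pairs $(L,h)$, where $F\subseteq L\subseteq\Gamma$ is a subgroup and $h\colon L\to F$ is a homomorphism equal to the identity on $F$. By Zorn's lemma we can fix a pair that is maximal under extension. Put $M=h^{-1}(R)$, a normal subgroup of $L$.

We denote by $\Pi_\pi$ the representation of $\Gamma$ induced by $\rho_\pi\circ h$. It acts on the square-summable sections of the homogeneous Hermitian bundle
$$\Gamma\times_L\Kc_\pi\to\Gamma/L.$$
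\end{construction}

\begin{lemma}\label{maximal}
Let $g\in\Gamma$ and $k\in\SO(3)$. Suppose that $M_1$ and $gM_1g^{-1}$ are subgroups of finite index in $M$, and that
$$h(gmg^{-1})=k\,h(m)\,k^{-1}\quad\mbox{for all }m\in M_1.$$
Then $g\in L$.
\end{lemma}

\begin{proof}
The group $h(M_1)$ has finite index in $R$, so it contains a nontrivial power of every $s\in S_0$. Hence $k\in F$ by Lemma~\ref{rigid}. Finite index subgroups of $R$ have trivial centralizer in $\SO(3)$, so $k$ is determined by $g$. The elements $g$ for which such $M_1$ and $k$ exist form a subgroup of $\Gamma$ containing $L$, and on this subgroup $g\mapsto k$ is a homomorphism extending $h$. By maximality the subgroup equals $L$.
\end{proof}

\begin{theorem}\label{universal}
If a countable group $\Gamma$ contains $\F_2$, then $\widehat\Gamma$ is universal.
\end{theorem}

\begin{proof}
We show that every intertwiner $T$ from $\Pi_\pi$ to $\Pi_{\pi'}$ is induced by an intertwiner from $\rho_\pi$ to $\rho_{\pi'}$. Let $\iota$ and $\iota'$ be the isometric inclusions of $\Kc_\pi$ and $\Kc_{\pi'}$ as the fibers over the base point. For $g\in\Gamma$ put $T_g=\iota'^*\,\Pi_{\pi'}(g)\,T\iota$. Then
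\begin{equation}\label{covariance}
T_{lgl'}=\rho_{\pi'}(h(l))\,T_g\,\rho_\pi(h(l'))\quad(l,l'\in L),
\end{equation}
and
\begin{equation}\label{summable}
\sum_{Lg\in L\backslash\Gamma}\|T_g\zeta\|^2=\|T\iota\zeta\|^2\quad(\zeta\in\Kc_\pi).
\end{equation}

Suppose that $T_g\ne0$. Choose a subspace $V=\C^3\otimes\eta$ of $\Kc_\pi$ with $T_gV\ne0$. By property~(a) of Construction~\ref{marking}, $V$ is invariant under $M$. By \eqref{covariance}, the Hilbert--Schmidt norm of $T_{gm}|_V$ is therefore the same for all $m\in M$. In view of \eqref{summable}, there are only finitely many cosets $Lgm$ with $m\in M$. That is, $M_1=M\cap g^{-1}Lg$ has finite index in $M$.

For $m\in M_1$, formula \eqref{covariance} gives
\begin{equation}\label{twisted}
\rho_{\pi'}(h(gmg^{-1}))\,T_g=T_g\,\rho_\pi(h(m)).
\end{equation}
So $T_gV$ is invariant under $\rho_{\pi'}(h(gmg^{-1}))$, and property~(b) forces $gmg^{-1}\in M$. Hence $M_1=M\cap g^{-1}Mg$. Since $(T^*)_{g^{-1}}=(T_g)^*\ne0$, the same argument applies to $T^*$ and $g^{-1}$. It shows that $M\cap gMg^{-1}=gM_1g^{-1}$ has finite index in $M$ too.

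Taking a suitable matrix coefficient of \eqref{twisted} in the last two tensor factors, we find a nonzero $k\in M_3(\C)$ such that
$$h(gmg^{-1})\,k=k\,h(m)\quad\mbox{for all }m\in M_1.$$
Passing to the real or the imaginary part, we may assume that $k$ is real. The matrix $k^\top k$ commutes with the irreducible group $h(M_1)$, so it is scalar. After multiplication by a real number, $k\in\SO(3)$. Lemma~\ref{maximal} now yields $g\in L$.

Thus $T$ maps the fiber over the base point into the fiber over the base point, and so it is induced by the intertwiner $T_1$ from $\rho_\pi$ to $\rho_{\pi'}$. By property~(c), $\Pi_\pi$ is irreducible whenever $\pi$ is, and two such representations $\Pi_\pi,\Pi_{\pi'}$ are equivalent if and only if $\pi$ and $\pi'$ are.

Finally, fix unit vectors $e\in\C^3$ and $\xi\in\Hc_\omega$. To a pure state $\varphi$ of $C^*(\langle S_2\rangle)$, with GNS representation $\pi$, assign the function on $\Gamma$ that vanishes off $L$ and is given on $L$ by
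$$l\mapsto(h(l)e\mid e)\;\bigl(\omega(q(h(l)))\xi\mid\xi\bigr)\;\varphi(r(h(l))).$$
This is a vector state of $\Pi_\pi$, and it depends continuously on $\varphi$. Hence $\widehat\F_\infty\le\widehat\Gamma$, and Proposition~\ref{simple} completes the proof.
\end{proof}

\section{Orbit spaces and unitary duals}

We now prove the two main theorems. They use the following known facts.
\begin{itemize}
\item[(1)] If $A$ is not of type~I, then $\widehat A$ is nonstandard and $\widehat{\CAR}\le\widehat A$ (\cite{Gl61}; see \cite{Fa12}).
\item[(2)] A countable group is of type~I if and only if it is virtually abelian \cite{Th68}.
\item[(3)] If $\Gamma$ is a countable amenable group, then $\widehat\Gamma\le\widehat{\CAR}$ (Elliott and Sutherland; see \cite{El77}, \cite{Ts15}).
\end{itemize}

\begin{theorem}\label{main}
Let $\SL(2,\Z)$ act by left translations on $\SL(2,\Z_p)$, where $\Z_p$ is the ring of $p$-adic integers. Put
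$$A_0=\CAR,\qquad A_1=C(\SL(2,\Z_p))\rtimes_r\SL(2,\Z),$$
and let $A_2$ be the algebra of Proposition~\ref{simple}. These are simple separable unital $C^*$-algebras with nonstandard spectra, and
$$\widehat{A_0}<\widehat{A_1}<\widehat{A_2}.$$
Moreover, $\widehat{A_1}$ is not reducible to the spectrum of any nuclear $C^*$-algebra, and $\widehat{A_2}$ is not reducible to the spectrum of any exact $C^*$-algebra.
\end{theorem}

\begin{proof}
The subgroup $\SL(2,\Z)$ is dense in $\SL(2,\Z_p)$, so the action is free and minimal. Hence $A_1$ is simple \cite{AS94}. It is exact because $\SL(2,\Z)$ is an exact group (see \cite{BO08}). All three algebras are simple, unital and infinite-dimensional, hence not of type~I. By (1) and Proposition~\ref{simple}, their spectra are nonstandard and $\widehat{A_0}\le\widehat{A_1}\le\widehat{A_2}$.

By Selberg's theorem, the representations of $\SL(2,\Z)$ on the functions of mean zero on the groups $\SL(2,\Z/p^n\Z)$ have a uniform spectral gap (see \cite{Lu94}). So the action on $\SL(2,\Z_p)$ with its Haar measure is strongly ergodic. Example~\ref{crossed} provides a nontrivial invariant family in $P(A_1)$ over this action. By Remark~\ref{families}(ii) and Theorem~\ref{nuclear}, $\widehat{A_1}$ is not reducible to the spectrum of a nuclear algebra, in particular not to $\widehat{A_0}$.

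By Corollary~\ref{notuniversal}, the universal spectrum $\widehat{A_2}$ is not reducible to the spectrum of an exact algebra, in particular not to $\widehat{A_1}$.
\end{proof}

\begin{theorem}\label{groups}
Let $\Gamma$ be a countably infinite group that is amenable or contains $\F_2$. Exactly one of the following holds:
\begin{itemize}
\item[{\rm(i)}] $\Gamma$ is virtually abelian, and $\widehat\Gamma$ is an uncountable standard Borel space.
\item[{\rm(ii)}] $\Gamma$ is amenable but not virtually abelian, and $\widehat\Gamma$ is bireducible with $\widehat{\CAR}$.
\item[{\rm(iii)}] $\Gamma$ contains $\F_2$, and $\widehat\Gamma$ is universal.
\end{itemize}
Two such groups have bireducible duals if and only if they fall under the same case. This applies in particular to all countably infinite linear groups.
\end{theorem}

\begin{proof}
An infinite virtually abelian group has a standard dual by (2) and \cite{Gl61}. This dual is uncountable, since an abelian subgroup of finite index has uncountably many characters and each irreducible representation contains only finitely many of them. Case~(ii) follows from (1)--(3), and case~(iii) is Theorem~\ref{universal}.

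Within each case the duals are thus bireducible. Those in (i) differ from the others by~(1). Those in (ii) and (iii) differ by Theorem~\ref{main}. The last assertion follows from the Tits alternative \cite{Ti72}, applied to the finitely generated subgroups.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a countable group.
\begin{itemize}
\item[{\rm(a)}] $\Gamma$ is amenable if and only if the dual of the wreath product $(\Z/2\Z)\wr\Gamma$ is reducible to $\widehat{\CAR}$.
\item[{\rm(b)}] If $\Gamma$ is exact and contains $\F_2$, then $\widehat{C^*_r(\Gamma)}<\widehat\Gamma$.
\end{itemize}
\end{corollary}

\begin{proof}
If $\Gamma$ is amenable, so is the wreath product, and (3) applies. If not, the Bernoulli action on $X=\{0,1\}^\Gamma$ has spectral gap, because $L^2(X)\ominus\C1$ is contained in a multiple of the regular representation. The algebra $C(X)\rtimes_r\Gamma$ is a quotient of $C^*((\Z/2\Z)\wr\Gamma)$, so (a) follows from Example~\ref{crossed} and Theorem~\ref{nuclear}. Assertion (b) follows from Corollary~\ref{notuniversal} and Theorem~\ref{universal}.
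\end{proof}

\begin{remark}
\normalfont
We do not know whether Theorem~\ref{groups} extends to all nonamenable groups without free subgroups, nor whether there are infinitely many pairwise nonbireducible nonstandard spectra. Our results cover all maps between spectra that have a Borel lifting or an analytic graph. They say nothing about abstract isomorphisms of the quotient $\sigma$-algebras that have no measurable lifting.
\end{remark}

\end{document}
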